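# SHAPES AND HALF-SPACE VELOCITIES FOR MONOTONE GROWTH MODELS WHICH DO NOT SOLIDIFY

Claude

*Autonomous unpublished manuscript*

We study finite range monotone random cellular automata on $\mathbf Z^d$ for which the empty state is a trap. Occupied sites may become vacant, and neither additivity nor symmetry is assumed. We prove that every such model either dies out exponentially fast or moves half-spaces with a deterministic velocity in every direction. When a single particle can give rise to arbitrarily large occupied boxes, we prove an almost sure shape theorem and a complete convergence theorem throughout the survival phase. For all other rules, analogous results hold as soon as large boxes spread at least linearly. An example shows that the limiting measure can differ from the upper invariant measure, and that the shape can be strictly smaller than the Wulff transform of the half-space velocities.

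**1. Introduction.** The first two questions about a random growth model are how fast a flat interface moves and what shape emerges from a finite seed. In dimension two and higher, the general answers rest on one of two structural assumptions.

The first is *solidification*: an occupied site stays occupied. It underlies Richardson's shape theorem [18]. Gravner and Griffeath [13] treated monotone solidifying rules which are symmetric, supercritical and locally regular. They proved that half-space velocities exist and that the shape is their Wulff transform. Their martingale estimate uses the fact that an unlucky update is made up after a short delay. They left monotone dynamics which do not solidify as an open challenge ([13], Section 2).

The second is *additivity*: particles reproduce without cooperating. The shape and complete convergence theorems for the contact process [3, 10] depend on it. Deshayes and Siest [7], building on [11], proved a shape theorem for a general class of additive models with linear growth, and stated their belief that additivity is unnecessary. Without additivity, Bezuidenhout and Gray [2] proved, for a class of attractive spin systems, that critical processes die out and supercritical ones survive in slabs. More is known in one dimension [4, 14] and for particular models (see the discussion in [7]). To our knowledge, however, there has been no general theorem on velocities, shapes or convergence.

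The aim of this paper is to remove both assumptions. The resulting class contains critical oriented percolation, voter models, threshold growth with deaths, and models of sexual reproduction with several stable phases [9, 20].

We turn to the definitions. Fix $d\ge1$, an integer $R\ge 1$ and a neighborhood $\mathcal N\subset\mathbf Z^d\cap B(0,R)$, where $B(x,r)$ is the closed Euclidean ball. A *rule* is a nondecreasing map $\pi:2^{\mathcal N}\to[0,1]$ with $\pi(\varnothing)=0$. *These are our only standing assumptions.* Given i.i.d. variables $U_{x,t}$, uniform on $(0,1)$, put
$$A_t=\{x:U_{x,t}\le\pi((A_{t-1}-x)\cap\mathcal N)\},\qquad t=1,2,\dots .$$
We write $P^F$ when $A_0=F\cap\mathbf Z^d$, and $H(u,r)=\{x\in\mathbf R^d:\langle x,u\rangle\le r\}$.

THEOREM 1. *For every rule, exactly one of the following holds.*

(1) *There are $C,c>0$ such that $P^{\mathbf Z^d}(0\in A_t)\le Ce^{-ct}$.*

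(2) *There is a Lipschitz function $w:S^{d-1}\to\mathbf R$ such that, for every $u\in S^{d-1}$ and $\varepsilon>0$, the dynamics started from $H(u,0)$ satisfies*
$$\sup_{x\notin H(u,(w(u)+\varepsilon)t)}P(x\in A_t)\le Ce^{-ct},\qquad \lim_{t\to\infty}\ \sup_{x\in H(u,w(u)t)}P(\operatorname{dist}(x,A_t)>\varepsilon t)=0,$$
*with $C,c>0$ depending on $u$ and $\varepsilon$. Thus $A_t/t\to H(u,w(u))$ in probability, locally in the Hausdorff metric.*

An automaton which applies i.i.d. nonconstant monotone local maps has the law of a rule in our sense. For such automata, "effective edge speeds" appear as a heuristic in [19].

For finite seeds, let $Q_n=[-n,n]^d\cap\mathbf Z^d$ and $A^{(n)}=\{x:x+Q_n\subset A\}$. Let $G$ be the event that for every $n$ there is a $t$ with $A_t^{(n)}\neq\varnothing$. A rule *survives* if, from some finite set, $A_t\ne\varnothing$ for all $t$ with positive probability. It is *irreducible* if for every $n$ there is a $t$ with $P^{\{0\}}(A_t^{(n)}\neq\varnothing)>0$. For this it suffices that $\pi(\{y\})>0$ for all $y$ in a set whose differences generate $\mathbf Z^d$. Finally, a rule is *supercritical* if large boxes spread at least linearly, that is, if for some $c>0$
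$$\sup_{n\ge1}\ \limsup_{t\to\infty}\ P^{Q_n}\big(\operatorname{diam}A_t^{(n+1)}\ge ct\big)=1.\tag{1.1}$$

THEOREM 2. (1) *For a supercritical rule, $P^{Q_N}(G)\to1$ as $N\to\infty$. There are an integer $n$ and a compact convex set $L$ with nonempty interior such that, for every finite $A_0$ and every $N\ge n$,*
$$A_t^{(N)}/t\to L\quad\text{in the Hausdorff metric, a.s. on }G.$$

(2) *An irreducible rule is supercritical if and only if it survives. In that case, for every finite $A_0$, the event $G$ a.s. coincides with survival, and $A_t/t\to L$ a.s. on this event.*

Condition (1.1) is clearly necessary for the conclusion of part (1). It holds for the models of [13], by Lemma 2.1 there, and it persists when a small death probability is added (Remark 2 in Section 7). The next theorem describes the state inside the shape.

THEOREM 3. *Let the rule be supercritical. Among translation invariant stationary measures under which arbitrarily large occupied boxes exist a.s., there is a stochastically smallest one, $\nu$. Let $\rho$ be its density. If $A_0$ is finite and $P(G)>0$, then the following hold conditionally on $G$.*

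(1) *If $x_t\in\mathbf Z^d$ and $x_t/t\to v$, the law of $A_t-x_t$ converges to $\nu$ when $v\in\operatorname{int}L$, and to $\delta_\varnothing$ when $v\notin L$.*

(2) *The measure $t^{-d}\sum_{x\in A_t}\delta_{x/t}$ converges in probability to $\rho$ times Lebesgue measure on $L$.*

If the rule is *symmetric*, meaning $-\mathcal N=\mathcal N$ and $\pi(-S)=\pi(S)$, then $L=-L$ and so $0\in\operatorname{int}L$. This gives complete convergence.

COROLLARY 1.1. *For a symmetric irreducible rule which survives, and any finite $A_0$, the law of $A_t$ converges to $P(\text{extinction})\,\delta_\varnothing+P(\text{survival})\,\nu$.*

By monotonicity, $L$ is contained in the Wulff set $\bigcap_uH(u,w(u))$. In [13] the two sets are equal, and for the contact process $\nu$ is the upper invariant measure. Neither identity extends to our setting.

THEOREM 4. *There is a symmetric, irreducible, supercritical rule on $\mathbf Z^2$ for which $L\ne\bigcap_uH(u,w(u))$ and $\nu$ is not the upper invariant measure.*

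The proof of Theorem 1 uses no concentration inequality, in contrast to [13] and to related work on oriented games [12]. We define $w$ as an *upper* velocity and consider a direction in which it is differentiable. In such a direction a shallow dent in the interface is repaired only very slowly. If macroscopic holes had probability bounded below, dents would accumulate and slow the interface below $w$, a contradiction. This is the mechanism which destroys exact stability in [13], Section 3, applied here to the unknown function $w$ through Rademacher's theorem. The absence of directed crossings in fractal percolation [5] was a second source of the idea.

The paper is organized as follows. Theorem 1 is proved in Section 2. Section 3 contains a block construction, which is used in Sections 4 and 5 to prove Theorems 2 and 3. Section 6 gives the example for Theorem 4, and Section 7 collects some remarks.

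We use the following facts throughout. Let $\mathcal F_t=\sigma\{U_{x,s}:s\le t\}$.

- The state of $x$ at time $t$ is increasing in $A_0$ and depends on $A_0$ only within $B(x,Rt)$. Each particle has a *line of ancestors*, a path of occupied sites back to time 0 with steps of length at most $R$.
- Events increasing in $(A_t)$ are positively correlated (Harris' inequality). So if a union of $J$ such events has probability greater than $1-\varepsilon$, one of them has probability greater than $1-\varepsilon^{1/J}$ (the *square root trick*).
- By Lévy's zero–one law, an event $E$ occurs a.s. on $\{\limsup_tP(E\mid\mathcal F_t)>0\}$.

Positive constants $C,c$ may change from line to line.

**2. Proof of Theorem 1.** For $u\in S^{d-1}$ and $v\in\mathbf R$, let
$$f_t(u,v)=\sup_{y\in\mathbf R^d,\ r\in\mathbf R}P^{H(u,r)}\big(A_t\cap B(y,t)\not\subset H(u,r+vt)\big).$$
The same bound applies to every $A_0$ with $A_0\cap B(y,(R+1)t)\subset H(u,r)$. The function $f_t$ is nonincreasing in $v$ and vanishes for $v\ge R$. Comparing $\langle x-y,u\rangle$ with $\langle x-y,u'\rangle$ on the two balls gives
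$$f_t\big(u',v+(R+2)|u-u'|\big)\le f_t(u,v).\tag{2.1}$$
Define
$$w(u)=\inf\{v:f_t(u,v)\to0\text{ as }t\to\infty\}.$$
By (2.1), either $w\equiv-\infty$ or $w$ is finite and Lipschitz. In the second case, (2.1) and compactness give
$$\sup_uf_t(u,w(u)+\eta)\to0\qquad\text{for every }\eta>0.\tag{2.2}$$

The first lemma is a last passage comparison, similar to those in [13].

LEMMA 2.1. *There is an $N_0=N_0(d,R)$ with the following property. Suppose that for some $T\ge 1$, $\lambda>0$ and $v_1\le v_2$,*
$$\kappa:=N_0\big(e^{\lambda(v_1-v)}+f_T(u,v_1)e^{\lambda(v_2-v)}+f_T(u,v_2)e^{\lambda(R-v)}\big)<1.$$
*Then $f_t(u,v)\le Ce^{-ct}$ for all $t$.*

PROOF. The balls $B(y,T)$, $y\in(T/\sqrt d)\mathbf Z^d$, cover $\mathbf R^d$. Call $y'$ a neighbor of $y$ if $B(y',T)$ meets $B(y,(R+1)T)$, and let $N_0$ be the number of neighbors. Start from $H(u,r)$ and put
$$m_k(y)=\max\{\langle x,u\rangle:x\in A_{kT}\cap B(y,T)\},\qquad\max\varnothing=-\infty.$$
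Let $M$ be the maximum of $m_k$ over the neighbors of $y$. Then $m_{k+1}(y)\le M+RT$. Given $\mathcal F_{kT}$, the probability that $m_{k+1}(y)>M+v_iT$ is at most $f_T(u,v_i)$. Hence
$$E\big(e^{\lambda(m_{k+1}(y)/T-v)}\mid\mathcal F_{kT}\big)\le\frac\kappa{N_0}\sum_{y'}e^{\lambda m_k(y')/T},$$
with the sum over neighbors of $y$. By induction, $E\exp(\lambda(m_k(y)-r-vkT)/T)\le\kappa^k$.

Let $k=\lfloor t/T\rfloor$. A particle outside $H(u,r+vt)$ at time $t$ has an ancestor outside $H(u,r+vkT-(R+|v|)T)$ at time $kT$. If the particle is in a given ball of radius $t$, the ancestor is in one of $C(k+1)^d$ balls of the cover. Markov's inequality finishes the proof. □

LEMMA 2.2. *If $v>w(u)$, then $f_t(u,v)\le Ce^{-ct}$. If $v_1<w(u)$, then $f_T(u,v_1)>1/(4N_0)$ for all large $T$.*

PROOF. For the first claim, apply Lemma 2.1 with $v_1=v_2\in(w(u),v)$, taking $\lambda$ large and then $T$ large.

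For the second, suppose $f_T(u,v_1)\le1/(4N_0)$ for arbitrarily large $T$, and let $a=w(u)-v_1$. Choose $\lambda$ with $N_0e^{-\lambda a/2}\le1/4$, and then $\eta\in(0,a/2)$ with $e^{2\lambda\eta}\le2$. With $v=w(u)-\eta$ and $v_2=w(u)+\eta$ we get $\kappa\le\frac14+\frac12+o(1)$ along these $T$. So $f_t(u,w(u)-\eta)\to0$, contrary to the definition of $w$. □

If $w\equiv-\infty$, take $v<-(R+1)$. Since $B(0,(R+1)t)\subset H(u,(R+1)t)$, we have $P^{\mathbf Z^d}(0\in A_t)\le f_t(u,v)$, and alternative (1) holds. The two alternatives clearly exclude each other. From now on $w$ is finite. Lemma 2.2 gives the first estimate in alternative (2), and it remains to show that
$$g_t(u,\varepsilon):=\sup_{x\in H(u,w(u)t)}P^{H(u,0)}(A_t\cap B(x,\varepsilon t)=\varnothing)\to0.\tag{2.3}$$

Extend $w$ to a positively homogeneous Lipschitz function on $\mathbf R^d$. By Rademacher's theorem and homogeneity, it is differentiable at a dense set of unit vectors. Fix such a vector $u$ and let $b=\nabla w(u)$. Then
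$$w(u)=\langle b,u\rangle,\qquad w(q)-\langle b,q\rangle=o(|q-u|)\quad\text{as }q\to u.\tag{2.4}$$

Given integers $m,s\ge1$ and $y\in\mathbf R^d$, define for $0\le t\le ms$
$$y_t=y+bt,\qquad D_t=B\big(y_t,\,s+(R+|b|)(ms-t)\big),\qquad\tilde A_t=A_t\cap D_t.$$
If $x\in D_{t+h}$, then $B(x,Rh)\subset D_t$. So $\tilde A_{t+h}$ is contained in the dynamics restarted from $\tilde A_t$ at time $t$. For $\vartheta\ge0$, let
$$\phi_\vartheta(x)=\langle x,u\rangle-\vartheta|x|^2/s,\qquad X_t^\vartheta=\max\{\phi_\vartheta(x-y_t):x\in\tilde A_t\}.$$
The next lemma says that shallow dents persist. Its proof is a test function computation of the kind used for monotone schemes [1].

LEMMA 2.3. *For every $m$ and $\eta>0$ there is a $\theta\in(0,1)$ such that the event*
$$X^\vartheta_{(j+1)s}\le X^\vartheta_{js}+\eta\theta s\qquad\text{for all }0\le j<m\text{ and }\vartheta\in\{0,\theta\}$$
*has probability tending to 1 as $s\to\infty$, uniformly in $y$ and $A_0$.*

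PROOF. Let $K=1+(R+|b|)m$ and $C_1=(R+1+|b|)^2$. By (2.4), choose $\theta\le1/(4K)$ so that $w(q)-\langle b,q\rangle\le\eta\theta/3$ whenever $|q-u|\le2K\theta$. Fix an integer $\ell\ge6C_1/\eta$, and divide each $[js,(j+1)s]$ into $\ell$ intervals with integer lengths between $s/(2\ell)$ and $2s/\ell$.

Consider one such interval $[t,t+h]$, with $\tilde A_t\neq\varnothing$, and a point $z\in D_{t+h}$. Put $\zeta=z-y_{t+h}$ and $q=u-2\vartheta\zeta/s$. Then $|q-u|\le2K\theta\le1/2$, and
$$\phi_\vartheta(\zeta+\xi)=\phi_\vartheta(\zeta)+\langle q,\xi\rangle-\vartheta|\xi|^2/s.$$
Taking $\xi=x-z+bh$, we see that each $x\in\tilde A_t\cap B(z,(R+1)h)$ satisfies
$$\langle q,x-z\rangle\le r:=X_t^\vartheta-\phi_\vartheta(\zeta)-h\langle q,b\rangle+C_1\theta h^2/s.$$
By (2.2), with conditional probability $1-o(1)$ given $\mathcal F_t$, each $x\in\tilde A_{t+h}\cap B(z,h)$ satisfies $\langle q,x-z\rangle\le r+h(w(q)+\eta\theta/3)$. For such $x$,
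$$\phi_\vartheta(x-y_{t+h})\le\phi_\vartheta(\zeta)+\langle q,x-z\rangle\le X_t^\vartheta+\eta\theta h.$$
The number of intervals, and the number of balls $B(z,h)$ needed to cover $D_{t+h}$, are bounded independently of $s$. A union bound completes the proof. □

LEMMA 2.4. *If $w$ is differentiable at $u$, then (2.3) holds for all $\varepsilon>0$.*

PROOF. Suppose not. Then there are $\varepsilon,\delta\in(0,1)$, arbitrarily large $s$, and points $x_s\in H(u,w(u)s)$ such that
$$P^{H(u,0)}(A_s\cap B(x_s,3\varepsilon s)=\varnothing)\ge\delta.$$
We consider only such $s$. We claim that, once $s$ is large, for every $z\in\mathbf R^d$,
$$A_0\subset H(u,\langle z,u\rangle+\varepsilon s)\quad\Longrightarrow\quad P(A_s\cap B(z+bs,\varepsilon s)=\varnothing)\ge\delta.\tag{2.5}$$
Indeed, take $a\in\mathbf Z^d$ within $\sqrt d$ of $z+bs-x_s+(\varepsilon s+\sqrt d)u$. As $\langle bs-x_s,u\rangle\ge0$, we have $A_0\subset a+H(u,0)$. Also $B(z+bs,\varepsilon s)\subset a+B(x_s,3\varepsilon s)$. This proves (2.5).

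Let $m$ be a large integer, to be specified. Put $\eta=\varepsilon^2/(2m)$, take $\theta$ from Lemma 2.3, and let $T=ms$. Start from $H(u,r)$, and let $y$ lie on its boundary, so that $X_0^0\le0$. On the event of Lemma 2.3,
$$X^0_{js}\le j\eta\theta s\le\varepsilon s\qquad\text{for all }j\le m.$$
Say that there is a *hole at step $j$* if $\tilde A_{js}$ misses $B(y_{js},\varepsilon s)$. By (2.5), this has conditional probability at least $\delta$ given $\mathcal F_{(j-1)s}$, provided $X^0_{(j-1)s}\le\varepsilon s$. Hence, with probability at least $1-(1-\delta)^m-o(1)$, the event of Lemma 2.3 occurs and there is a hole at some step $j\le m$. In that case $X^\theta_{js}\le(j\eta-\varepsilon^2)\theta s$, and therefore
$$X_T^\theta\le(m\eta-\varepsilon^2)\theta s=-\theta\varepsilon^2s/2.$$
With $\beta=\theta\varepsilon^2/4$, it follows that
$$A_T\cap B(y_T,\varepsilon s/2)\subset H(u,r+w(u)T-\beta s).$$

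The center $y_T$ can be any point of the hyperplane $\langle x,u\rangle=r+w(u)T$. Since $\beta\le\varepsilon/4$, the part of a ball of radius $T$ which lies within $\beta s$ of this hyperplane is covered by $C_d(m/\varepsilon)^d$ balls $B(y_T,\varepsilon s/2)$. Consequently,
$$f_T(u,w(u)-\beta/m)\le f_T(u,w(u)+\beta/m)+C_d(m/\varepsilon)^d\big((1-\delta)^m+o(1)\big).$$
Choose $m$ so that $C_d(m/\varepsilon)^d(1-\delta)^m<1/(4N_0)$. This fixes $\theta$ and $\beta$. Letting $s\to\infty$ contradicts Lemma 2.2. □

PROOF OF THEOREM 1 (CONCLUDED). Let $u$ be arbitrary and $\varepsilon\le1$. Take a direction of differentiability $u'$, and let $\eta=|u-u'|$. Fix $x\in H(u,w(u)t)$. Within $B(x,(R+1)t)$, the half-space $H(u,0)$ contains $H(u',r')$, where $r'=\langle x,u'-u\rangle-\eta(R+1)t$. Choose $a\in\mathbf Z^d$ with $r'-2\sqrt d\le\langle a,u'\rangle\le r'$. Then $a+H(u',0)\subset H(u',r')$, and since $w$ is Lipschitz, $x$ is within $C\eta t+2\sqrt d$ of $a+H(u',w(u')t)$. For small $\eta$ and large $t$, this gives $g_t(u,\varepsilon)\le g_t(u',\varepsilon/2)$, which tends to 0. □

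**3. A block construction.** This section follows the strategy of Bezuidenhout and Grimmett [3] and Bezuidenhout and Gray [2]. We give a proof because we need a version in discrete time, with steps of fixed duration and without a positive death probability.

The dynamics *confined* to a space-time region is obtained by deleting, after each update, all particles outside the region. It is smaller than the free dynamics and uses only the $U_{x,t}$ in the region.

*Condition $\mathrm B(K,\varepsilon)$.* There are integers $n,T\ge1$, a number $W>0$ and a function $\psi(x,t)=\langle x,e\rangle-vt$, with $e\in S^{d-1}$ and $v\in\mathbf R$, for which the following holds. Start from $Q_n$ and confine to $\{|\psi|\le KW\}$. Then, with probability greater than $1-\varepsilon$, there are $x^+,x^-\in A_T^{(n+1)}$ with $\pm\psi(x^\pm,T)\ge W$.

Suppose that the rule is irreducible and survives. A *trial for $Q_n$* at an occupied site restarts the dynamics from that site alone, for a fixed time $k=k(n)$. The time is chosen so that a translate of $Q_n$ is then occupied with probability $\alpha(n)>0$. Repeated trials show that $G$ occurs a.s. on survival. By Lévy's law and monotonicity, the extinction probability $\varepsilon_N$ from $Q_N$ tends to 0.

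LEMMA 3.1. *Let the rule be irreducible and survive. For all $n$ and $\varepsilon>0$ there is an $m$ such that, for all $A_0,D\subset\mathbf Z^d$,*
$$P\big(A_m\cap D\ne\varnothing,\ \operatorname{dist}(A_m^{(n)},D)>2Rm\big)\le\varepsilon.$$

PROOF. Divide $\mathbf Z^d$ into $J$ classes according to the first coordinate modulo $J$. For each $t$, Harris' inequality gives a class which $A_t$ misses with $P^{Q_N}$-probability at most $\varepsilon_N^{1/J}$. By translation, the same bound holds for every class under $P^{Q_{N+J}}$. Thus $\inf_tP^{Q_N}(|A_t|\ge J)\to1$ as $N\to\infty$, for each $J$. Simultaneous trials at distant sites are independent. So there is an $N$ such that
$$P^{Q_N}(A_t^{(n)}\ne\varnothing)\ge1-\varepsilon/2\qquad\text{for all }t\ge k(n).$$

Choose $I$ with $(1-\alpha(N))^I\le\varepsilon/2$, and let $m=Ik(N)+k(n)$. At each time $ik(N)$, $0\le i<I$, make a trial for $Q_N$ at a particle within $Rm$ of $D$, if there is one. If $A_m$ meets $D$, all $I$ trials are made. After the first success, restart from the box obtained. With probability at least $1-\varepsilon/2$ this gives a translate of $Q_n$ at time $m$, within $Rm$ of the site of the trial. □

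PROPOSITION 3.2. *Suppose that the rule is supercritical, or that it is irreducible and survives. Then there is an integer $K$ such that $\mathrm B(K,\varepsilon)$ holds for all $\varepsilon>0$.*

PROOF. Assume first (1.1), with its constant $c$. Choose $n$ and $T\ge n\sqrt d$ for which the probability in (1.1) is close to 1. Up to time $T$ the particles stay in $B(0,(R+1)T)$. Cover this ball by balls of radius $cT/8$ centered in it; the number needed does not depend on $n$ or $T$. By the square root trick there are two of them, with centers at least $3cT/4$ apart, which both meet $A_T^{(n+1)}$ with probability greater than $1-\varepsilon$. Let $e$ point from one center to the other, and choose $v$ so that $\psi(\cdot,T)$ vanishes at their midpoint. Then $|v|\le R+1$, and the condition holds with $W=cT/4$ and $K\ge8(R+1)/c$.

Now let the rule be irreducible and survive. Call an event *likely* if its probability exceeds $1-\varepsilon$. Fix $n$ with $\varepsilon_n<\varepsilon^3$, take $m$ from Lemma 3.1 for $n+1$ and $\varepsilon$, and let $W$ be a sufficiently large integer.

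*Step 1: choice of a slab.* For $|v|\le R$ let $\psi_v(x,t)=x_1-vt$. Along a line of ancestors, $\psi_v$ changes by at most $2R$ per step. Start from $Q_n$ and confine to $\{|\psi_v|\le2W\}$. Let $E_0(v,t)$ be the event that there is a particle at time $t$. Let $E_\pm(v,t)$ be the event that a particle with $\pm\psi_v\ge W$ appears by time $t$. Nothing is deleted until such a particle has appeared. So the union of the three events contains the survival event of the free dynamics, and one of the three is likely.

There is a $T_1$ such that, with probability greater than $1-\varepsilon^3$, the free dynamics covers a translate of $Q_W$ by time $T_1$. Hence for each $v$ one of $E_\pm(v,T_1)$ is likely. Let $T(v)\le T_1$ be the first $t$ at which one of $E_\pm(v,t)$ is likely, and label $v$ by the sign of such an event. Then $v=R$ has label $-$ and $v=-R$ has label $+$. So there are two values with opposite labels at distance at most $1/T_1$. Let $v$ be the one with the larger $T(v)$, and put $T=T(v)$ and $\psi=\psi_v$. By minimality $E_0(v,T-1)$ is likely. Also $T\ge(W-n)/(2R)$.

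We conclude that, for the dynamics confined to $\{|\psi|\le2W+1\}$, each of the following is likely: survival to time $T-1$; reaching $\psi\ge W-1$ by time $T$; reaching $\psi\le-W+1$ by time $T$.

*Step 2: moves.* Start from $Q_n$ and confine to $\{|\psi|\le3W\}$. Each of the following *moves* succeeds with probability at least $1-2\varepsilon$.

A *wait* of prescribed duration $t\in[m,T-1]$ produces a translate of $Q_{n+1}$ at time $t$. To see this, apply Lemma 3.1 from time $t-m$ with $D=\{x:|\psi(x,t)|\le2W+1\}$. For large $W$, the confinement has no effect near $D$ during these $m$ steps.

A *shift* of prescribed sign produces, at a stopping time in $[1,T]$, a translate of $Q_n$ whose center has $\pm\psi\ge W/2$. Indeed, on the corresponding event of Step 1, there are at least $W/(10R)$ consecutive times in $[0,T]$ at which some particle has $3W/4\le\pm\psi\le2W+1$. Make a trial for $Q_n$ at each multiple of $k(n)$ up to $T-k(n)$ at which such a particle exists. For large $W$, the probability that this many trials are made and all fail is at most $\varepsilon$.

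*Step 3: combining moves.* Perform moves in succession, restarting each from the translate of $Q_n$ at the last center obtained. A move changes $\psi$ by at most $3W$. A *round* consists of a wait of duration $T-1$ and eight shifts of the desired sign. It lasts between $T$ and $9T$ and gains at least $W$ in the desired direction.

Perform rounds until the elapsed time is at least $600T$. This takes between 67 and 600 rounds. Then reach time $610T$ exactly by 20 waits of nearly equal durations, which lie in $[m,T-1]$ for large $W$. These lose at most $60W$. At most 5420 moves are used for each sign. Thus $\mathrm B(2\cdot10^4,\,3\cdot10^4\varepsilon)$ holds, and $\varepsilon$ was arbitrary. □

A *point* is a pair $z=(x,t)\in\mathbf Z^d\times T\mathbf Z_+$, with $T$ as in the next lemma. Let $o=(0,0)$. There is an *arrow* from $(x,t)$ to $(x',t+T)$ if the dynamics restarted at time $t$ from $x+Q_n$ covers $x'+Q_{n+1}$ at time $t+T$.

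LEMMA 3.3. *For each integer $K$ there is a $\delta_K>0$ such that $\mathrm B(K,\delta_K)$ implies the following. There are $n$, $T$ and a stopping time $\tau\in\{T,2T,\dots,\infty\}$ such that*
$$P(\tau=\infty)\ge1/2,\qquad P(t<\tau<\infty)\le Ce^{-ct},$$
*and on $\{\tau>jT\}$ there is a chain of $j$ arrows starting at $o$.*

PROOF. Write $T_0$ for the time in $\mathrm B(K,\delta_K)$ and put $T=3KT_0$. Say that a translate of $Q_n$ at time $jT$ *sits at* $(i,j)$ if its center has $|\psi-2iKW|\le KW$. From such a box, try to produce boxes sitting at $(i+1,j+1)$ and $(i-1,j+1)$. For each sign, apply the block condition $3K$ times, always stepping toward the value $\psi=2(i\pm1)KW$. Each step has size between $W$ and $KW$, so if all steps succeed the last box sits at the target.

These attempts fail with probability at most $6K\delta_K$, and use only variables with $|\psi-2iKW|\le4KW$. Call $(i,j)$ *closed* if they fail. Otherwise declare both targets *reached*, keeping one box at each reached site. Begin with $Q_n$ at $(0,0)$, and regard sites which are not reached as open.

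Given $\mathcal F_{jT}$, sites on level $j$ at mutual distances greater than 4 are independent. So any $k$ given sites are all closed with probability at most $(6K\delta_K)^{k/5}$. Let $\tau/T$ be the first level with no reached site. If $jT<\tau<\infty$, the reached set is surrounded by a contour of some length $l\ge j$. There are at most $3^l$ contours of length $l$, and each forces at least $l/8$ specified sites to be closed ([8], Section 10). Summing over $l$ gives both bounds when $\delta_K$ is small. □

**4. The shape theorem.** In this section and the next we assume the conclusion of Lemma 3.3, and fix its $n$, $T$ and $\tau$.

From $Q_n$, some translate of $Q_{n+1}$ is covered at time $T$ with positive probability. By Harris' inequality, the same holds with $n+j$ in place of $n$. Also $\pi(\mathcal N)>0$, so $Q_{N+R}$ can produce $Q_N$ in one step. Hence for every $N$ there are a $k_0(N)$ and vectors $a_k$ such that
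$$P^{Q_n}(a_k+Q_N\subset A_k)>0\qquad\text{for all }k\ge k_0(N).\tag{4.1}$$

A point $(x',t')$ is a *descendant* of $(x,t)$ if $t'\ge t$ and the dynamics restarted at time $t$ from $x+Q_n$ covers $x'+Q_n$ at time $t'$. This relation is reflexive and transitive, and it implies $|x'-x|\le R(t'-t)$. Let $\Theta_z$ be the shift of the variables $U$ which takes $z$ to $o$. The point $z=(x,t)$ is *alive* before its death time $t+\tau\circ\Theta_z$, and *immortal* if this time is infinite. It has descendants at all multiples of $T$ at which it is alive. Let $\bar P=P^{Q_n}(\,\cdot\mid\tau=\infty)$.

The following restart procedure is in the spirit of [10, 11].

LEMMA 4.1. *Let $t\in T\mathbf Z_+$, and let $z$ be an $\mathcal F_t$-measurable point with time at most $t$. There is an immortal point $Z$, with time $t+\Delta\ge t$, such that:*

(1) *the variables shifted by $\Theta_Z$ have law $\bar P$ and are independent of $\mathcal F_t$;*

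(2) *$P(\Delta>r\mid\mathcal F_t)\le Ce^{-cr}$;*

(3) *$Z$ is a descendant of $z$ if $z$ is alive at time $t+\Delta$.*

PROOF. Put $t_1=t$. Given $t_i<\infty$, let $Z_i$ be the lexicographically first descendant of $z$ at time $t_i$, or $(0,t_i)$ if there is none. Let $t_{i+1}$ be the death time of $Z_i$, and let $Z$ be the $Z_i$ which never dies. By the strong Markov property, the variables seen from $Z_i$ are independent of $\mathcal F_{t_i}$. This gives (1). It also shows that $\Delta$ is a geometric sum of independent copies of $\tau$ conditioned to be finite, which gives (2). Property (3) holds by construction. □

Fix $u\in S^{d-1}$. The *score* $\sigma(x,s)=\langle x,u\rangle+2Rs$ does not decrease from a point to its descendants. Let $t^*=t-3\sqrt t$, and let $X_t$ be the largest score of an immortal descendant of $o$ with time at most $t^*$, or 0 if there is none. Then $X_t$ is nondecreasing and $0\le X_t\le3Rt$.

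LEMMA 4.2. *There is a constant $h(u)$ such that $X_t/t\to h(u)+2R$, $\bar P$-a.s.*

PROOF. Let $t\le s\le2t$, with $t$ large. Then $(t+s)^*\ge t^*+s^*+\sqrt t$. Choose a multiple $t'$ of $T$ within $T$ of $t^*+\sqrt t/2$. Among the descendants of $o$ with time at most $t^*$ which are alive at time $t'$, let $z$ have the largest score ($z=o$ if there is none). Apply Lemma 4.1 to $z$ at time $t'$.

Outside an event of probability $Ce^{-c\sqrt t}$, all these living descendants are immortal and $Z$ has time at most $t^*+\sqrt t$. If in addition $\tau>t'$, then
$$\sigma(z)=X_t\qquad\text{and}\qquad X_{t+s}\ge\sigma(z)+X_s\circ\Theta_Z.$$
The two summands are independent under $P(\,\cdot\mid\tau>t')$, and this measure is within $Ce^{-ct}$ of $\bar P$ in total variation. So for every nondecreasing $g$ on $[0,3R(t+s)]$,
$$\bar Eg(X_{t+s})\ge Eg(X'_t+X''_s)-C\|g\|_\infty e^{-c\sqrt t},\tag{4.2}$$
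where $X'_t$ and $X''_s$ are independent and have the $\bar P$-laws of $X_t$ and $X_s$.

We now use the second moment argument of Kesten [17] and Hammersley [16]. With $g(x)=x$, (4.2) shows that for a suitable $C$ the sequence $b_t=\bar EX_t-C$ satisfies $b_{t+s}\ge b_t+b_s$ whenever $t\le s\le2t$. By a theorem of de Bruijn and Erdős [6], this restricted superadditivity implies that $b_t/t$ converges.

Next let $Y_t=3R-X_t/t$, and take $s=t$ and $g(x)=-(3R-x/(2t))^2$. Then
$$\bar EY_{2t}^2\le\bar EY_t^2-\tfrac12\operatorname{Var}_{\bar P}(Y_t)+Ce^{-c\sqrt t}.$$
So for each $j$ the variances are summable along $t=2^kj$, and $X_t/t$ converges a.s. along this sequence to $\lim b_t/t$. As $j$ is arbitrary and $X_t$ is monotone, the full sequence converges. □

LEMMA 4.3. *The function $h$ is the support function of a compact convex set $L\subset B(0,R)$. For every finite $A_0$ and $\varepsilon>0$, a.s.*
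$$A_t^{(n)}\subset t\,(L+B(0,\varepsilon))\quad\text{for all large }t.\tag{4.3}$$
*If $v$ is an exposed point of $L$, then $\bar P$-a.s. the distance from $t(v,1)$ to the set of immortal descendants of $o$ is $o(t)$.*

PROOF. Let $M_t=\max\{\langle x,u\rangle:x\in A_t^{(n)}\}$. Suppose that $\limsup M_t/t>h(u)$ with positive probability, for some finite $A_0$. Let $\mathcal E$ be the event that $\limsup\langle x,u\rangle/t>h(u)$ along the immortal points $(x,t)$ with $x\in A_t^{(n)}$. By (4.1), an occupied translate of $Q_n$ gives rise to such a point within a bounded time, with conditional probability bounded below. So Lévy's law gives $P^{A_0}(\mathcal E)>0$.

The event $\mathcal E$ is increasing in the initial set and unaffected by a fixed shift of the starting point. Thus (4.1) gives $P^{Q_n}(\mathcal E)>0$. On $\{\tau=\infty\}$ there are occupied translates of $Q_n$ at all multiples of $T$, so Lévy's law gives $\bar P(\mathcal E)=1$. This contradicts Lemma 4.2. Hence $\limsup M_t/t\le h(u)$ a.s., for every finite $A_0$.

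Under $\bar P$, for $t\in T\mathbf Z_+$, the point attaining $X_t$ has a descendant at time $t$. So $M_t\ge X_t-2Rt$, and $M_t/t\to h(u)$ along multiples of $T$. Thus $h$ is a limit of support functions of subsets of $B(0,R)$, and is itself such a support function. Finitely many directions $u$ now give (4.3).

Finally, let $v$ be the unique maximizer of $\langle\cdot,u\rangle$ on $L$, and let $(x,s)$ attain $X_t$. Then $s\to\infty$ and $X_t\le(h(u)+2R+o(1))s$. As $h(u)+2R>0$, this forces $s/t\to1$ and $\langle x/t,u\rangle\to h(u)$. By (4.3), $x/t\to v$. □

LEMMA 4.4. *The set $L$ has nonempty interior.*

PROOF. For $e\in Q_1$, move the endpoint of every arrow by $e$, and call the result an $e$-arrow. Since $e+Q_n\subset Q_{n+1}$, an $e$-arrow leads to a descendant. The arrows in different time intervals are independent and translation invariant in law. So the graph of $e$-arrows has the same law as the image of the graph of arrows under $(x,jT)\mapsto(x+je,jT)$.

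By (4.3), it follows that a.s. every infinite chain of arrows $(x_j,jT)$ from $o$ satisfies $\operatorname{dist}((x_j+je)/(jT),L)\to0$ for all $e\in Q_1$. Such a chain exists on $\{\tau=\infty\}$. Any limit point $v$ of $x_j/(jT)$ has $v+Q_1/T\subset L$, and $L$ is convex. □

LEMMA 4.5. *For every $\varepsilon>0$ there are $C,c$ such that, for all $v\in L$ and real $t>0$,*
$$\bar P\big(o\text{ has no immortal descendant within distance }\varepsilon t\text{ of }t(v,1)\big)\le Ce^{-c\sqrt t}.$$

PROOF. Fix a small $\eta>0$ and let $t$ be large. Let $s$ be a multiple of $T$ nearest to $\sqrt t$, and $k=\lfloor t/s\rfloor$. By Straszewicz's theorem, $L$ is the closed convex hull of its exposed points. So there is a finite set of exposed points, depending only on $\eta$, from which we can choose $v_1,\dots,v_k$ with average within $\eta$ of $v$.

Let $z_0=o$ and $I_j=[js-4\eta s,\,js-\eta s]$. The *candidates* at step $j$ are the descendants of $z_{j-1}$ with time in $I_j$ which are alive at time $js$. Let $z_j$ be a candidate closest to the target $z_{j-1}+s(v_j,1)$, and stop if there is none. This choice is $\mathcal F_{js}$-measurable. Call step $j$ *poor* if $z_{j-1}$ is defined and alive at time $js$, but no candidate is within $9(R+1)\eta s$ of the target.

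Given $\mathcal F_{(j-1)s}$, step $j$ is poor with probability at most $\eta$. Indeed, apply Lemma 4.1 to $z_{j-1}$ at time $(j-1)s$. By Lemma 4.3, with probability at least $1-\eta$ we have $\Delta\le\eta s$, and $Z$ has an immortal descendant within $\eta s$ of $Z+(1-3\eta)s(v_j,1)$. If $z_{j-1}$ is alive at time $js$, this descendant is a candidate within the required distance. By Azuma's inequality, at most $2\eta k$ steps are poor, except with probability $e^{-ck}$.

By Lemmas 3.3 and 4.1 and a union bound, the following also holds except with probability $Ce^{-c\sqrt t}$. Every point with $|x|\le Rt$ and time at most $t$ whose lifetime exceeds $\eta s$ is immortal, and has an immortal descendant in each later interval $I_j$, $j\le k$. On this event, if $o$ is immortal then all $z_j$ are defined and immortal. A poor step misses its target by at most $4(R+1)s$. Hence $|z_k-t(v,1)|\le C(R)\eta t$, which is at most $\varepsilon t$ for small $\eta$. □

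LEMMA 4.6. *For every compact $D\subset\operatorname{int}L$ there are $C,c$ such that, for all $t\in T\mathbf Z_+$, $x\in tD$ and $r>0$,*
$$\bar P\big(\operatorname{dist}(x,A_t^{(n)})>r\big)\le Ce^{-c\sqrt r}.$$

PROOF. Write $x=tv$, $t_k=2^{-k}t$ and $p_k=(t-t_k)(v,1)$, so that $p_0=o$. Choose $\varepsilon<1/4$, depending only on $D$, so small that
$$|z-p_k|\le\varepsilon t_k\quad\Longrightarrow\quad p_{k+1}-z=s(v',1)\ \text{ with }v'\in L,\ t_k/4\le s\le t_k.$$
Apply Lemma 4.5 with $\varepsilon/2$. Except with probability $C(1+t_k)^{d+1}e^{-c\sqrt{t_k}}$, every immortal point within $\varepsilon t_k$ of $p_k$ has an immortal descendant within $\varepsilon t_{k+1}$ of $p_{k+1}$.

Let $l$ be the first index with $t_l\le r/(3R+1)$, and sum over $k<l$. Except with probability $Ce^{-c\sqrt r}$, we find an immortal descendant of $o$ within $\varepsilon t_l$ of $p_l$. It has a descendant at time $t$, which lies within $(3R+1)t_l\le r$ of $x$. □

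PROOF OF THEOREM 2. By Proposition 3.2, the results of this section apply both to supercritical rules and to irreducible rules which survive. Let $N\ge n$. The outer bound for $A_t^{(N)}$ is (4.3).

For the inner bound, first work under $\bar P$, and fix a compact $D\subset\operatorname{int}L$. Given $t$, let $t'$ be the multiple of $T$ with $k_0(N)\le t-t'<k_0(N)+T$. Apply Lemma 4.6 to a slightly larger set, with $r=t^{1/4}$. By Borel–Cantelli, a.s. for large $t$ and every site $x\in tD$, the ball $B(x,\sqrt t)$ contains $ct^{1/4}$ sites of $A_{t'}^{(n)}$ at mutual distances at least $t^{1/4}$. Under $P(\,\cdot\mid\mathcal F_{t'})$, the dynamics restarted from these boxes are independent up to time $t$. By (4.1), each covers a translate of $Q_N$ at time $t$ with probability bounded below. So, again by Borel–Cantelli, a.s. for large $t$ every site of $tD$ is within $2\sqrt t$ of $A_t^{(N)}$. In view of Lemma 4.4, $A_t^{(N)}/t\to L$, $\bar P$-a.s.

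For a general finite $A_0$, (4.1) and Lévy's law show that a.s. on $G$ there is an immortal point $(x,t)$ with $x\in A_t^{(n)}$. There are countably many points, so the inner bound follows by monotonicity. We have also shown that $P^{Q_n}(G)\ge1/2$, and Lévy's law then gives $P^{Q_N}(G)\to1$. This proves the conclusion of part (1), which implies both survival and (1.1).

It remains to prove the outer bound for $A_t$ itself when the rule is irreducible. Suppose there are particles outside $t(L+B(0,2\varepsilon))$ for infinitely many $t$. Then a.s. infinitely many trials for $Q_n$ at such particles succeed, contrary to (4.3). □

**5. Convergence inside the shape.** Fix a finite $A_0$ and a compact $D\subset\operatorname{int}L$. Up to a set of arbitrarily small probability, $G$ is covered by finitely many events of the form $\{x\in A_t^{(n)},\ (x,t)\text{ is immortal}\}$. So Lemma 4.6 gives
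$$\lim_{r\to\infty}\ \limsup_{t\to\infty,\ t\in T\mathbf Z}\ \sup_{x\in tD}P\big(G,\ \operatorname{dist}(x,A_t^{(n)})>r\big)=0.\tag{5.1}$$

Let $g$ be an increasing function of the configuration which depends on finitely many sites and has values in $[0,1]$. Define
$$\Lambda(g)=\sup_{F\text{ finite}}\ \limsup_{t\to\infty}\ \sup_{x\in\mathbf Z^d}E^Fg(A_t-x).$$
This is the most that a finite seed can achieve in the long run. The next lemma shows that it is achieved everywhere inside the shape. It takes the place of the duality arguments used for additive models.

LEMMA 5.1. *For every $\varepsilon>0$ there is an $s$ such that $M_{x,t}=E(g(A_t-x)\mid\mathcal F_{t-s})$ satisfies*
$$\limsup_{t\to\infty}\ \sup_{x\in tD\cap\mathbf Z^d}E\big[\,|M_{x,t}-\Lambda(g)|\,;G\big]\le8\varepsilon.$$

PROOF. Write $\Lambda=\Lambda(g)$. Choose a finite $F$ and pairs $(x_i,t_i)$, with $t_i\to\infty$, such that $E^Fg(A_{t_i}-x_i)>\Lambda-\varepsilon$. Choose $r$ so that the upper limit in (5.1), for a slightly larger set than $D$, is less than $\varepsilon$. Take $N$ with $F+B(0,r)\subset[-N,N]^d$, and put $k_0=k_0(N)$. Let $\alpha>0$ be the least of the probabilities (4.1) for $k_0\le k<k_0+T$, and choose $J$ with $(1-\alpha)^{J/2}\le\varepsilon$. Keep $J$ of the pairs, relabeled so that $t_1>\dots>t_J$, with gaps at least $k_0+T$. Put $s=t_1$.

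For large $t$ and $x\in tD$, let
$$E_i=\{x-x_i+F\subset A_{t-t_i}\},\qquad \mathcal E=E_1\cup\dots\cup E_J.$$
Choose $k_i\in[k_0,k_0+T)$ so that $t-t_i-k_i$ is a multiple of $T$. Let $O_i$ be the event that $A^{(n)}_{t-t_i-k_i}$ has a site within $r$ of $x-x_i-a_{k_i}$. On $O_i$, the event $E_i$ has conditional probability at least $\alpha$ given $\mathcal F_{t-t_i-k_i}$. These attempts use disjoint time intervals. So the probability that at least $J/2$ of the $O_i$ occur while $\mathcal E$ fails is at most $\varepsilon$. Also $P(G\setminus O_i)\le\varepsilon$ for large $t$. By Markov's inequality, $P(G\setminus \mathcal E)\le3\varepsilon$.

Restarting at the first $E_i$ which occurs gives $M_{x,t}\ge(\Lambda-\varepsilon)P(\mathcal E\mid\mathcal F_{t-s})$. Since $P(G\mid\mathcal F_{t-s})\to\mathbb 1_G$ in $L^1$,
$$E[(\Lambda-M_{x,t})_+;G]\le\varepsilon+P(G\setminus \mathcal E)+o(1)\le4\varepsilon+o(1).$$

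On the other hand, let $G'\in\mathcal F_{t_0}$ for a fixed $t_0$. The set $A_{t_0}$ takes finitely many values, so the definition of $\Lambda$ gives $E[M_{x,t}-\Lambda;G']\le o(1)$, uniformly in $x$. By approximation, the same holds for $G$. Now use $|a|=a+2(-a)_+$. □

PROOF OF THEOREM 3. By Lemma 5.1, and since $P(G\mid\mathcal F_{t-s})\to\mathbb 1_G$, we have $E(g(A_t-x)\mid G)\to\Lambda(g)$ uniformly in $x\in tD$. The functions $g$ determine weak convergence. So there is a measure $\nu$ with $\int g\,d\nu=\Lambda(g)$, and part (1) holds for $v\in\operatorname{int}L$.

The limit is unchanged when $x$ or $t$ is shifted by a fixed amount. So $\nu$ is translation invariant, and it is stationary by the Feller property. By (5.1), $\nu$-a.s. there are occupied translates of $Q_n$, and by translation invariance there are infinitely many. By (4.1) and stationarity, arbitrarily large occupied boxes exist $\nu$-a.s.

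Let $\mu$ be any translation invariant stationary measure with this property. The process started from $\mu$ satisfies (5.1), with $G$ replaced by the whole probability space. The lower bound in the proof of Lemma 5.1 then gives $\int g\,d\mu\ge\Lambda(g)-4\varepsilon$ for every $\varepsilon$. Hence $\mu$ dominates $\nu$.

By Harris' inequality,
$$P^{A_0}(x\in A_t)^{|Q_n|}\le P^{A_0+Q_n}(x\in A_t^{(n)}).\tag{5.2}$$
By (4.3), the right side tends to 0 uniformly over $x\notin t(L+B(0,\varepsilon))$. This completes part (1).

For part (2), take $g(A)=\mathbb 1_{\{0\in A\}}$. Given $\mathcal F_{t-s}$, the variables $g(A_t-x)-M_{x,t}$ are centered, and independent at distances greater than $2Rs$. So Lemma 5.1 implies that, on $G$, $t^{-d}|A_t\cap tD|\to\rho\operatorname{vol}(D)$ in probability for every closed cube $D\subset\operatorname{int}L$. By (5.2), the expected number of particles outside $t(L+B(0,\varepsilon))$ is $o(t^d)$. Since $\partial L$ has measure zero, part (2) follows. □

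**6. An example.** We add to an additive rule a fast mechanism which works for half-spaces, but which a growing seed can use only rarely.

Let $d=2$, and let $\pi_0(S)=p$ if $S$ meets $Q_1$ and $\pi_0(S)=0$ otherwise. Fix $p<1$ so that this rule survives. It is symmetric and irreducible, so its shape contains a ball $B(0,r)$ with $r>0$. Fix an integer $K\ge15/r$. For a large integer $m$, let $I^\pm=\{\pm Km\}\times\{-2m,\dots,2m\}$ and $\mathcal N=Q_1\cup I^+\cup I^-$, and put
$$\pi(S)=\begin{cases}1,&\text{if }S\supset I^+\text{ or }S\supset I^-,\\ \pi_0(S),&\text{otherwise.}\end{cases}$$
This rule is symmetric and irreducible, and it survives.

Start from $A_0=\{0\}$. A *block* is a segment $\{x_1\}\times[im,(i+1)m)$ at a time $t$. It is *full* if all its sites are occupied.

LEMMA 6.1. *There is a $c>0$ such that, for all large $m$, any $k$ given blocks at distinct times are all full with probability at most $e^{-cmk}$.*

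PROOF. Call a block at a time $t\ge1$ an *error* if $U_{x,t}\le p$ at all its sites. Errors are independent and have probability $p^m$. No block is full at time 0. If the block $(x_1,i,t)$ is full and is not an error, then for one choice of sign both $(x_1\pm Km,i+1,t-1)$ and $(x_1\pm Km,i-1,t-1)$ are full.

Within each residue class of $x_1$ modulo $Km$, the full blocks are therefore among the 0's of the following Toom rule on $\mathbf Z^2$. It starts with all 1's. A site receives a 1 if it is not an error and both its upper diagonal neighbors, or both its lower diagonal neighbors, had 1's at the previous time.

We use Toom's contour bound ([20]; see also [13], Theorem 5.1, and [19]). There is an absolute constant $C_0$ such that a 0 at a given site at time $t$ implies the following event $E_j$, for some $j\ge1$: one of at most $C_0^j$ prescribed connected graphs, each with at most $C_0j$ vertices and with all times in $(t-C_0j,t]$, contains at least $j/C_0$ errors. In particular, $P(E_j)\le(Cp^{m/C_0})^j$.

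Suppose all $k$ blocks are full. The latest has an event $E_{j_1}$. Discard the blocks in the time range of this event, take the latest remaining block and its event $E_{j_2}$, and so on. For a given sequence $j_1,j_2,\dots$, these events are independent. The sum $J=j_1+j_2+\cdots$ is at least $k/C_0$, and at most $2^J$ sequences have sum $J$. So the probability is at most $\sum_{J\ge k/C_0}(2Cp^{m/C_0})^J$. □

PROOF OF THEOREM 4. Comparison with $\pi_0$ gives $w(u)\ge r$. The deterministic part of the rule gives $w(u)\ge m(K|u_1|-2)$. Using the first bound when $|u_1|\le r/3$ and the second otherwise, we get $w(u)\ge3|u_1|$. So the Wulff set contains $(3,0)$.

Every particle has a line of ancestors in which each step is either in $Q_1$ or a *jump* by $(\pm Km,0)$ from the center of an occupied segment of $4m+1$ sites. A jump thus starts in a full block. If $x\in A_t$ and $x_1>2t$, the line has $k\ge t/(Km)$ jumps. There are at most $2^k\binom tk$ choices of their signs and times. Given these, with successive time gaps $s_1,\dots,s_k$, there are at most $\prod(2s_i+1)^2\le(3t/k)^{2k}$ choices of their starting sites. By Lemma 6.1,
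$$P(A_t\text{ has a site with }x_1>2t)\le\sum_{k\ge t/(Km)}\big(50(Km)^3e^{-cm}\big)^k.$$
For large $m$ this tends to 0 as $t\to\infty$. By Theorem 2, $L\subset\{x_1\le2\}$, so $(3,0)\notin L$.

Finally, $P(x\in A_t)\le p+2e^{-cm}$ for $t\ge1$, so $\rho<1$ when $m$ is large. The upper invariant measure is concentrated on $\mathbf Z^2$. □

The difference between the two measures does not depend on $\mathbf Z^2$ being a trap. Replace the value 1 in the definition of $\pi$ by $1-\delta$. The bound on $\rho$ still holds. The convex hulls of $I^+$ and $I^-$ are disjoint, so by Toom's stability theorem [20] the density of the upper invariant measure tends to 1 as $\delta\to0$.

**7. Final remarks.**

REMARK 1 (Large deviations). For the solidifying models of [13], both estimates in Theorem 1(2) are exponential. The second cannot be exponential in general. For critical oriented percolation on $\mathbf Z$, the density $\rho_t=P^{\mathbf Z}(0\in A_t)$ tends to 0 [3, 15], but not exponentially fast. By Harris' inequality, an interval of length $2\varepsilon t$ is empty with probability at least $(1-\rho_t)^{2\varepsilon t+1}=e^{-o(t)}$.

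REMARK 2 (Stability of supercriticality). By Sections 3 and 4, a rule is supercritical if and only if $\mathrm B(K,\delta_K)$ holds for some $K$. This is a strict inequality for an event involving finitely many sites. So, for fixed $\mathcal N$, the supercritical rules form an open set. For irreducible rules this is a discrete-time version of the theorem of [2].

REMARK 3 (Open questions). We do not know whether the convergence in Theorem 1 is always almost sure. We expect our arguments to extend to attractive spin systems in continuous time, where the speed of propagation is bounded only with high probability, but we have not carried this out. Finally, the Wulff construction fails in Section 6 because a solid half-space starts in a phase which a finite seed cannot sustain. This suggests the following replacement.

CONJECTURE 7.1. *Take an irreducible rule which survives, and occupy each site of $H(u,0)$ independently with a sufficiently small probability $q>0$. Then the interface has a velocity $w_*(u)$ which does not depend on $q$, and $L=\bigcap_uH(u,w_*(u))$.*
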